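\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\A{\mathcal A}
\def\eps{\varepsilon}
\DeclareMathOperator{\Vis}{Vis}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Visible parts and overlaps]{On visible parts of self-similar sets with arbitrary overlaps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the visible parts of planar self-similar sets with finite rotation group, under no separation condition. We prove that the visible part has Hausdorff dimension one in every direction along which the projection of the set contains an interval, and that almost every direction has this property when the set has dimension greater than one. The visibility conjecture follows for all these sets. This settles the case of self-similar sets without rotations, which Orponen recently singled out as open.
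\end{abstract}

\maketitle

\section{Introduction}

\subsection{Problem and state of the art}

Let $K\subset\R^2$ be compact and let $\theta$ be a unit vector. The \emph{visible part} of $K$ in the direction $\theta$ is
\[
\Vis_\theta(K)=\{z\in K : z+\tau\theta\notin K \text{ for all }\tau>0\}.
\]
It has the same projection as $K$ along $\theta$. Marstrand's theorem \cite{Mar} therefore gives $\dim\Vis_\theta(K)\ge\min(1,\dim K)$ for almost every $\theta$, where $\dim$ is the Hausdorff dimension. The \emph{visibility conjecture}, see \cite{JJMO} and \cite[Problem 11]{Mat04}, predicts equality.

We are interested in self-similar sets, that is, nonempty compact sets with
\[
K=\bigcup_{i\in\A}\varphi_i(K),\qquad \varphi_i(z)=r_iO_iz+a_i,
\]
where $\A$ is finite, $0<r_i<1$, $O_i\in O(2)$ and $a_i\in\R^2$. The \emph{rotation group} $G$ is the group generated by the $O_i$.

\subsubsection{General compact sets}

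After earlier bounds of Orponen \cite{O23} and D\k{a}browski \cite{Da}, Orponen and Rutar \cite{OR} proved that $\dim\Vis_\theta(K)\le 3/2$ for almost every $\theta$. Orponen \cite{O26} showed that $3/2$ is attained. The conjecture is thus false in general, and the question is now to find the classes of sets for which it holds.

\subsubsection{Ahlfors regular sets}

For Ahlfors regular sets of dimension $s>1$, which include the self-similar sets with weak separation, D\k{a}browski \cite{Da} obtained a bound smaller than $s$. Li and Taylor \cite{LT} improved it to the minimum of $3/2$ and $s-(s-1)/(3+\sqrt{8-2s})$.

\subsubsection{Self-similar sets}

The bound $1$ is known for connected self-similar sets without rotations \cite{JJMO}, and under a convex open set condition when all projections are intervals \cite{FF}. The work closest to ours is that of E.~and M.~J\"arvenp\"a\"a, Suomala and Wu \cite{JJSW}, who assume a finite rotation group and a separation condition. They obtain the bound $1$ when the projection is a countable union of intervals. When the projection merely contains an interval, they obtain a bound smaller than $\dim K$. Orponen points out in \cite[Section 1]{O26} that the conjecture is undecided for general self-similar sets, already when $G$ is trivial.

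\subsubsection{Overlaps}

Without separation, two pieces of the construction can be distinct and yet super-exponentially close \cite{Ba,BK}. This is the situation that Hochman's method \cite{Ho} does not reach. The dimension of self-similar measures on the line has recently been computed without any separation \cite{OA}. We do not use this result: visible parts are not self-similar, and they change with the direction.

\subsubsection{Intervals in projections}

When $\dim K>1$, almost every projection of $K$ has positive length \cite{Mar}. For self-similar sets and measures, much smaller exceptional sets and $L^q$ densities are obtained in \cite{SS,Sh}. These results do not give intervals. For sums of nonlinear Cantor sets, Moreira and Yoccoz \cite{MY} obtain intervals after a perturbation of the sets, which is not available here.

\subsection{Results}

\begin{theo}\label{main}
Let $K\subset\R^2$ be a self-similar set with finite rotation group. Then, for almost every $\theta$,
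\[
\dim\Vis_\theta(K)=\min(1,\dim K).
\]
\end{theo}

Nothing is assumed about the overlaps, the contraction ratios, the connectedness of $K$ or its projections. The theorem splits into two independent statements.

\subsubsection{A fixed direction}

The first statement has no exceptional directions.

\begin{theo}\label{fixed}
Let $K\subset\R^2$ be a self-similar set with finite rotation group. If the projection of $K$ along $\theta$ contains an interval, then $\dim\Vis_\theta(K)=1$.
\end{theo}

Compared with \cite{JJSW}, this gives the optimal Hausdorff dimension from a single interval, and it removes the separation condition.

\subsubsection{Almost every direction}

The second statement supplies the interval. We know of no reference for it, and give a complete proof.

\begin{theo}\label{interval}
Let $K\subset\R^2$ be a self-similar set with finite rotation group and $\dim K>1$. Then the projection of $K$ along almost every direction contains an interval.
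\end{theo}

We do not treat infinite rotation groups. The proof of Theorem \ref{fixed} relies on the fact that the pieces of $K$ are seen under finitely many angles.

\subsection{Overview of the proofs}

Both proofs bear some resemblance to an argument of Maucourant and Schapira \cite{MS}. To study a unipotent flow, whose orbits correspond to lines in the boundary of hyperbolic space, they work with couples of points. They modify a couple, without affecting the property they care about, until its two points lie on one line. In large dimension, the $L^2$ form of Marstrand's theorem provides many such aligned couples. A second moment computation over them, combined with renormalisation, then shows that invariant functions cannot fluctuate. Their paper does not deal with visibility. We use an alignment step for Theorem \ref{fixed}, and a second moment over aligned couples for Theorem \ref{interval}, where, like them, we rely on the $L^2$ form of Marstrand's theorem.

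\subsubsection{Aligning a couple of visible points}

The argument has three steps.
\begin{itemize}
\item Outside a set of dimension at most one, a visible point $y$ has, at every small scale, a visible point $x$ well behind it and almost on the same line (Lemma \ref{overhang}).
\item Replacing subwords in the coding of $y$ moves a small copy of $K$ and keeps it in front of $x$. Its projection contains an interval, which serves as a screen, as in \cite{JJSW}. If there are enough replacements in both directions, the screen can be aligned with $x$, which is impossible (Lemma \ref{align}).
\item There are few codings with few replacements (Proposition \ref{count}).
\end{itemize}
As in \cite{Ho}, the last step examines words at scales much finer than their own. We have no control on how fine these scales are, so we use many word lengths at once. The words of different lengths that act at a given scale occupy disjoint parts of the coding. They share a single bounded allowance of information, and so one of the lengths receives almost none of it.

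\subsubsection{Continuity of projected densities}

Consider a line along which the projected density has a large fluctuation at some scale. It meets many couples of small pieces of $K$, each of which has a large fluctuation along the same line. On average over the couple and the direction, the positions of the line in the two pieces are independent. Hence the measure of the set of bad lines is squared, while the number of scales is less than doubled (Proposition \ref{square}). Marstrand's estimate starts this iteration, and after finitely many steps there are no bad lines left.

\subsection{Organization of the paper}

Section \ref{setup} fixes the notation. Theorem \ref{fixed} is proved in Section \ref{secfixed}. Theorems \ref{interval} and \ref{main} are proved in Section \ref{secae}.

\section{Setup and notations}\label{setup}

\subsection{Words and cylinders}

From now on $G$ is finite. We may assume that $K$ is not a point, and we normalise so that $0\in K$ and $\diam K=1$. For a finite word $w=i_1\cdots i_n$, write
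\[
\varphi_{i_1}\circ\dots\circ\varphi_{i_n}(z)=\Lambda_wz+a_w,\qquad \Lambda_w=r_wO_w,\qquad K_w=\Lambda_wK+a_w .
\]
We call $r_w$ the \emph{ratio} of $w$, $\Lambda_w$ its \emph{linear part} and $K_w$ its \emph{cylinder}. We have $|a_w|\le1$ and $a_{ww'}=a_w+\Lambda_wa_{w'}$.

Since $G$ is finite, each of its elements is of the form $O_w$. We can therefore fix $\rho\in(0,\min r_i]$ such that every word $w$ has an extension $ww'$ with $O_{ww'}=\mathrm{Id}$ and $r_{w'}\ge\rho$.

A ratio depends only on the number of occurrences of each letter. So there is a constant $C$ such that, for all $L\ge1$,
\begin{equation}\label{types}
\#\{\Lambda_w : r_w\ge\rho^22^{-L}\}\le (CL)^{\#\A}.
\end{equation}

\subsection{Codings and times}

An infinite word $\omega$ is a \emph{coding} of $y$ if $y\in K_w$ for all its prefixes $w$. Every point of $K$ has a coding. For an integer $t\ge0$, called a \emph{time}, let $\omega[t]$ be the shortest prefix of ratio at most $2^{-t}$. Then
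\[
\rho2^{-t}<r_{\omega[t]}\le 2^{-t}.
\]
For $t<t'$, define the subword $\omega[t,t']$ by $\omega[t']=\omega[t]\,\omega[t,t']$. Its ratio is greater than $\rho2^{t-t'}$. Two time intervals are called \emph{disjoint} if their interiors are disjoint.

\subsection{A separated subsystem}

The following reduction is standard, see \cite{PS}.

\begin{lem}\label{subsystem}
If $\dim K>1$, then $K$ contains a nonempty compact set $K'$ which is the disjoint union of $M$ translates of $\lambda K'$, where $0<\lambda<1$ and $M\lambda>1$.
\end{lem}

\begin{proof}
Let $1<\sigma<\dim K$. For infinitely many $t$, the set $K$ contains at least $2^{\sigma t}$ points at mutual distances greater than $2^{1-t}$. The prefixes $\omega[t]$ of their codings have disjoint cylinders. Extend each prefix to a word with trivial orthogonal part and ratio at least $\rho^22^{-t}$. By \eqref{types}, some $M\ge 2^{\sigma t}(Ct)^{-\#\A}$ of these words have the same ratio $\lambda$. For large $t$ we have $M\lambda>1$. Let $K'$ be the attractor of the corresponding maps.
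\end{proof}

\section{Alignment in a fixed direction}\label{secfixed}

In this section $\theta$ is fixed and $\Vis=\Vis_\theta(K)$. Put $h(z)=z\cdot\theta$ and $p(z)=z\cdot\theta^\perp$, where $\theta^\perp$ is a unit vector orthogonal to $\theta$.

Assume that $p(K)$ contains an interval of length $\kappa>0$. By the choice of $\rho$, each $p(K_w)$ contains an interval of length $\kappa\rho r_w$. Fix an integer $q\ge1$ with $\kappa\rho^22^q\ge1$, and put $Q=2^{q+1}$. For every infinite word $\omega$ and every integer $T\ge q$,
\begin{equation}\label{screen}
p(K_{\omega[T-q]})\text{ contains a closed interval of length }2^{-T}.
\end{equation}

\subsection{Hidden cylinders and overhanging points}

A cylinder that meets $\Vis$ is determined by one-dimensional data.

\begin{lem}\label{top}
If $\Lambda_w=\Lambda_{w'}$, $p(a_w)=p(a_{w'})$, and both $K_w$ and $K_{w'}$ meet $\Vis$, then $K_w=K_{w'}$.
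\end{lem}

\begin{proof}
We have $K_{w'}=K_w+\tau\theta$ for some $\tau\in\R$. If $\tau>0$, no point of $K_w$ is visible. If $\tau<0$, no point of $K_{w'}$ is visible.
\end{proof}

Let $D\ge q$ be an integer. A point $y\in\Vis$ \emph{$D$-overhangs at scale $T$} if there exists $x\in\Vis$ with
\[
|p(x)-p(y)|\le 2^{-T}\qquad\text{and}\qquad h(x)<h(y)-2^{D-T}.
\]

\begin{lem}\label{overhang}
The set of points of $\Vis$ that fail to $D$-overhang at infinitely many integer scales has dimension at most $1$.
\end{lem}

\begin{proof}
Cover $K$ by $O(2^T)$ strips of width $2^{-T}$ parallel to $\theta$. If two points of $\Vis$ in the same strip both fail to $D$-overhang at scale $T$, their values of $h$ differ by at most $2^{D-T}$. The points that fail at scale $T$ are thus covered by $O(2^T)$ sets of diameter at most $2^{D-T+1}$. For every $\sigma>1$, the series $\sum_T2^{T}2^{-\sigma T}$ converges, and the lemma follows.
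\end{proof}

\subsection{Switches}

A \emph{switch} for $\omega$ on the time interval $[t,t']$ is a word $w$ with the same linear part as $\omega[t,t']$. Its \emph{displacement} is the real number
\[
p\bigl(\Lambda_{\omega[t]}(a_w-a_{\omega[t,t']})\bigr).
\]
Replacing $\omega[t,t']$ by $w$ in a longer prefix of $\omega$ translates the cylinder of that prefix, and shifts its projection by the displacement. Since linear parts are preserved, the displacements of switches on disjoint intervals add up.

\begin{lem}\label{align}
Let $\omega$ be a coding of a point $y$ which $D$-overhangs at scale $T\ge D$. Consider switches for $\omega$ on pairwise disjoint intervals contained in $[T-D,T-q]$. Let $\mathcal S$ be the set of total displacements of all subfamilies, the empty one included. Then some closed interval of length $2^{-T}$ contained in $[-Q2^{-T},Q2^{-T}]$ misses $\mathcal S$.
\end{lem}

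\begin{proof}
Let $x$ be as in the definition of overhanging, and let $I$ be the interval given by \eqref{screen}. Every point of $I$ is within $2^{q-T}$ of $p(y)$, so $p(x)-I\subset[-Q2^{-T},Q2^{-T}]$.

Suppose that $p(x)-I$ contains an element of $\mathcal S$. Carrying out the corresponding switches in $\omega[T-q]$ gives a word $w$ with $p(x)\in p(K_w)$. Choose $z\in K_w$ with $p(z)=p(x)$. The word $w$ begins with $\omega[T-D]$, so $|z-y|\le2^{D-T}$. Hence $h(z)>h(x)$, which contradicts $x\in\Vis$.
\end{proof}

\subsection{Blocks and signs}

Fix $\eps\in(0,1/2)$, and then an integer $J$ with
\begin{equation}\label{J}
\eps J\ge 1+8Q\bigl(q+7+\log_2(1/\eps)\bigr).
\end{equation}

\subsubsection*{Levels}

Put $L_0=1$ and $D_0=q$. We define integers $L_j$ and $D_j$ inductively, for $1\le j\le J$. Let $L_j$ be a multiple of $L_{j-1}$ with
\begin{equation}\label{L}
\eps L_j\ge D_{j-1}+2 .
\end{equation}
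For $j=1$, we also require that $(CL_1)^{\#\A}\le2^{\eps L_1}$, with $C$ as in \eqref{types}.

A \emph{block of level $j$} is a time interval $\beta=[t,t+L_j]$, where $t\ge0$ is a multiple of $L_j$. Given $\omega$, define the \emph{value} of $\beta$ and its set of \emph{possible values} by
\[
b=p(\Lambda_{\omega[t]}a_{\omega[t,t+L_j]}),\qquad
V=\{p(\Lambda_{\omega[t]}a_w):\Lambda_w=\Lambda_{\omega[t,t+L_j]}\}.
\]
Then $b\in V\subset[-2^{-t},2^{-t}]$, and $V-b$ is the set of displacements of the switches on $\beta$. The value of a block is the sum of the values of its sub-blocks of any given lower level.

Since $G$ is finite, the set $V/r_{\omega[t]}$ belongs to a finite family of finite sets, independent of $\omega$ and $t$. So we can choose $D_j\ge L_j+D_{j-1}$ such that distinct points of $V$ are always at distance at least $2^{-t-D_j}$. No upper bound on $D_j$ will be needed. Finally, put $D=2D_J$.

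\subsubsection*{Bisections}

Partition $\R$ into the half-open dyadic intervals of length $2^{-t-L_j-D_{j-1}}$. The one that contains $b$ is the \emph{cell} of $\beta$. By \eqref{L}, there are at most $2^{(1+\eps)L_j}$ possible cells.

We locate $b$ in its cell by bisection. Start with the set $S$ of points of $V$ in the cell. As long as $S$ has at least two points, split it at the midpoint of $[\min S,\max S]$, putting the midpoint itself on the left, and replace $S$ by the part that contains $b$.

The \emph{scale} of such a bisection is the integer $T$ with $2^{-T-1}<\diam S\le2^{-T}$. Its \emph{sign} is $+$ if $b$ is in the left part, and $-$ otherwise. Each bisection at least halves the diameter, so the scales strictly increase.

If $\beta$ has a bisection of scale $T$, we call it a \emph{$T$-block} and give it the sign of that bisection. Moving $b$ to the endpoint of $S$ on the other side shows that
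\begin{equation}\label{disp}
\begin{gathered}
\text{a $T$-block carries a switch whose displacement has the sign}\\
\text{of the block, and absolute value in }(2^{-T-2},2^{-T}].
\end{gathered}
\end{equation}
Moreover, $2^{-t-D_j}\le\diam S\le2^{-t-L_j-D_{j-1}}$. It follows that
\begin{equation}\label{window}
\text{a $T$-block of level $j$ is contained in }[T-D_j,\,T-D_{j-1}].
\end{equation}
In particular, for a given $T$, the $T$-blocks of all levels are pairwise disjoint, and those of higher level come earlier.

\subsection{Constraints on the signs}

Fix $T_0\ge D$. Let $Y$ be the set of points of $\Vis$ that $D$-overhang at every integer scale $T\ge T_0$. Let $\omega$ be a coding of a point of $Y$, and let $N$ be a multiple of $L_J$. From now on we only consider blocks contained in $[0,N]$. The notation $O(1)$ stands for a quantity bounded independently of $N$ and $\omega$.

For each $T$, list the $T$-blocks of all levels in chronological order. Let $n_T$ be their number, and let $\chi_T$ be the number of sign changes in the list. We call $T$ \emph{mixed} if $\chi_T\ge1$. By \eqref{window}, we have $n_T\le D_J$, and $n_T=0$ unless $0\le T\le N+D_J$.

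\begin{lem}\label{constraints}
Let $T\ge T_0$.
\begin{enumerate}
\item We have $\chi_T\le8Q$.
\item If $T'\le T-q-3$ is mixed, then $n_T\le2^{T-T'+4}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Suppose that there are at least $4Q$ $T$-blocks of each sign. By \eqref{disp}, the partial sums of the positive displacements go from $0$ to beyond $Q2^{-T}$, in steps of size at most $2^{-T}$. The negative displacements do the same on the other side. This contradicts Lemma \ref{align}. So one of the two signs occurs fewer than $4Q$ times, and $\chi_T\le 8Q$.

(2) Suppose that $n_T>2^{T-T'+4}$. Then $T-T'\le D_J$. By symmetry, we may assume that more than $2^{T-T'+3}$ of the $T$-blocks have sign $-$. Since $T'$ is mixed, there is a $T'$-block $\beta'$ of sign $+$. It carries a switch whose displacement $\tau$ satisfies
\[
Q2^{-T}\le2^{-T'-2}<\tau\le2^{-T'}.
\]

At most one $T$-block overlaps $\beta'$. Indeed, let $j'$ be the level of $\beta'$. By \eqref{window}, the $T$-blocks of level less than $j'$ come after $\beta'$. Any other $T$-block that overlaps $\beta'$ contains it, and $T$-blocks are pairwise disjoint.

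So there are $2^{T-T'+3}$ $T$-blocks of sign $-$ that are disjoint from $\beta'$. The absolute values of their displacements add up to more than $2\cdot2^{-T'}\ge\tau+Q2^{-T}$. Adding these displacements to $\tau$ one at a time, we go from above $Q2^{-T}$ to below $-Q2^{-T}$, in steps of size at most $2^{-T}$. All the blocks used lie in $[T'-D_J,T-q]\subset[T-D,T-q]$. This again contradicts Lemma \ref{align}.
\end{proof}

Let $\chi_{T,j}$ be the number of $T$-blocks of level $j$ whose sign differs from that of their predecessor in the list. Put $e_{T,j}=1$ if the list begins with a block of level $j$, and $e_{T,j}=0$ otherwise. The \emph{cost of level $j$} is
\[
W_j(\omega)=\sum_{T:\,n_T\ge1}\bigl(e_{T,j}+\chi_{T,j}\log_2(n_T/\eps)\bigr).
\]

\begin{lem}\label{cheap}
There is a level $j$ with $W_j(\omega)\le\eps N+O(1)$.
\end{lem}

\begin{proof}
Let $T_1<T_2<\dots$ be the mixed scales that are at least $T_0$. For $i>q+3$, Lemma \ref{constraints}(2) gives
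\[
\log_2n_{T_i}\le4+T_i-T_{i-q-3}.
\]
The differences telescope, so $\sum_i\log_2n_{T_i}\le(q+7)N+O(1)$.

For each $T$, we have $\sum_je_{T,j}\le1$ and $\sum_j\chi_{T,j}=\chi_T$. The scales $T<T_0$ contribute $O(1)$ to the costs. By Lemma \ref{constraints}(1),
\[
\sum_{j=1}^JW_j(\omega)\le N+8Q\bigl(q+7+\log_2(1/\eps)\bigr)N+O(1).
\]
The lemma follows from \eqref{J}.
\end{proof}

\subsection{Counting the cylinders}

\begin{prop}\label{count}
As $\omega$ ranges over the codings of points of $Y$, the cylinder $K_{\omega[N]}$ takes at most $2^{(1+5\eps)N+O(1)}$ values.
\end{prop}

\begin{proof}
We first fix the following data:
\begin{itemize}
\item the linear parts of the subwords of $\omega$ on the blocks of level $1$, for which there are at most $2^{\eps N}$ choices;
\item a level $j$ given by Lemma \ref{cheap}, for which there are $J$ choices;
\item the cells of the blocks of level $j$, for which there are at most $2^{(1+\eps)N}$ choices.
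\end{itemize}
The first item determines $\Lambda_{\omega[N]}$ and the set of possible values of every block of every level. The values of the blocks of level $j$ add up to $p(a_{\omega[N]})$. By Lemma \ref{top}, it is enough to show that, with these data fixed, the sequence of values of level $j$ has at most $2^{3\eps N+O(1)}$ possibilities.

We use the argument behind Kraft's inequality: we generate a random sequence of values of level $j$, and show that each possibility has a large probability. The generation proceeds in stages $T=0,1,\dots,N+D_J$. At stage $T$ we choose the signs of the bisections of scale $T$ in the blocks of level $j$.

At the beginning of stage $T$, two things are known.
\begin{itemize}
\item The current set $S$ of each block of level $j$ is known. So we know which of these blocks are $T$-blocks. Let $n$ be their number.
\item The $T$-blocks of higher level and their signs are known. Indeed, a block $[t,t+L_j]$ contained in $[0,T-D_j]$ has no bisection of scale greater than $t+D_j$, and $t+D_j<T$, so its value has been chosen. By summation we know the values of all blocks of higher level contained in $[0,T-D_j]$. By \eqref{window}, these include all $T$-blocks of higher level.
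\end{itemize}
If $n\ge1$, go through the $T$-blocks of level $j$ in chronological order. A block that has no predecessor in the list of all $T$-blocks receives a uniformly random sign. Any other block receives the sign opposite to that of its predecessor with probability $\eps/n$, and the same sign otherwise. After the last stage, all values of level $j$ are determined.

Suppose that the stages before $T$ have reproduced the signs of $\omega$. If $n=0$, there is nothing to choose at stage $T$. Otherwise $1\le n\le n_T$, and stage $T$ reproduces the signs of $\omega$ with probability at least
\[
2^{-e_{T,j}}(\eps/n)^{\chi_{T,j}}(1-\eps/n)^n\ \ge\ (1-\eps)\,2^{-e_{T,j}}(\eps/n_T)^{\chi_{T,j}}.
\]
Since $1-\eps\ge2^{-2\eps}$, the sequence of values of $\omega$ is generated with probability at least
\[
(1-\eps)^{N+D_J+1}\,2^{-W_j(\omega)}\ge2^{-3\eps N-O(1)}.
\]
There are at most $2^{3\eps N+O(1)}$ sequences with such a probability.
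\end{proof}

\subsection{Proof of Theorem \ref{fixed}}

The cylinders $K_{\omega[N]}$ have diameter at most $2^{-N}$, so Proposition \ref{count} gives $\dim Y\le1+5\eps$. The set $\Vis$ is the union of the sets $Y$, over all $T_0\ge D$, and of the set in Lemma \ref{overhang}. Hence $\dim\Vis\le1+5\eps$, and $\eps$ is arbitrary. Conversely, $p(\Vis)=p(K)$ contains an interval, so $\dim\Vis\ge1$. \qed

\section{Intervals in almost every projection}\label{secae}

Assume that $\dim K>1$, and take $K'$, $M$, $\lambda$ from Lemma \ref{subsystem}. Define $s\in(1,2]$ by $M=\lambda^{-s}$. In this section, words are written in the alphabet $\Delta\subset\R^2$ of the $M$ translation vectors of this subsystem. For $w\in\Delta^n$, the corresponding piece of $K'$ is $\lambda^nK'+a_w$.

Let $\mu$ be the self-similar measure that gives each of these pieces the mass $M^{-n}$. Since the pieces are disjoint, $\mu(B(z,r))\lesssim r^s$, and
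\begin{equation}\label{sep}
|a_w-a_{w'}|\gtrsim\lambda^j\quad\text{if $w,w'\in\Delta^n$ differ within their first $j$ letters.}
\end{equation}
Implicit constants may depend on the subsystem and on fixed exponents, but not on scales, points or directions. The Lebesgue measure of $B\subset\R$ is denoted by $|B|$.

We use the projections $p_v(x,y)=x+vy$, with $v\in[-1,1]$. Up to a scalar factor, these are the projections along the directions within $\pi/4$ of the vertical axis.

\subsection{Approximate densities}

Fix a smooth function $\psi\ge0$ of integral $1$, supported in $[-1,1]$ and positive on $[-1/2,1/2]$. For $k\ge0$, put
\begin{gather*}
f_k(v,\xi)=\int\lambda^{-k}\psi\bigl(\lambda^{-k}(\xi-p_vz)\bigr)\,d\mu(z),\qquad g_k=f_{k+1}-f_k,\\
F_k(v)=\sup_\xi\,\lambda^{-k}\mu\{z:|\xi-p_vz|\le\lambda^k\}.
\end{gather*}
The quantity $F_k(v)$ is comparable to $\|f_k(v,\cdot)\|_\infty$. Therefore
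\begin{equation}\label{sup}
\|g_k(v,\cdot)\|_\infty\lesssim F_k(v)\lesssim1+\sum_{i<k}\|g_i(v,\cdot)\|_\infty .
\end{equation}
If $|v'-v|\le\lambda^k$, then $F_k(v')\lesssim F_k(v)$. Differentiating under the integral sign gives, for such $v'$,
\begin{equation}\label{lip}
|g_k(v',\xi')-g_k(v,\xi)|\lesssim\lambda^{-k}F_k(v)\bigl(|v'-v|+|\xi'-\xi|\bigr).
\end{equation}

By self-similarity,
\begin{equation}\label{renorm}
g_{n+u}(v,\xi)=(M\lambda)^{-n}\sum_{w\in\Delta^n}g_u(v,\xi_w),\qquad \xi_w=\lambda^{-n}(\xi-p_va_w).
\end{equation}
All the functions $g_u(v,\cdot)$ are supported in a fixed interval $[-R,R]$. We call $w$ \emph{active} if $|\xi_w|\le R$. The piece of an active word has mass $M^{-n}$ and projects within $O(\lambda^n)$ of $\xi$. Applying this remark to $K'$, or inside one of its pieces, we get for $0\le j\le n$
\begin{equation}\label{active}
\#\{\text{active words with a given prefix of length }j\}\lesssim(M\lambda)^{n-j}F_{n-j}(v).
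\end{equation}

\subsection{Two second moment estimates}

The first estimate below is the usual Sobolev form of Marstrand's theorem. It is also the starting point of \cite{O23,Da}. The second one concerns the number of nearly aligned couples of pieces,
\[
P_{n,m}(v)=\sup_{\tau\in\R}\#\{(w,w')\in\Delta^n\times\Delta^n:|p_v(a_w-a_{w'})-\tau|\le\lambda^{n+m}\}.
\]

\begin{lem}\label{moments}
For $0<\sigma<s-1$ and $0\le m\le(s-1)n$, we have
\[
\int_{-1}^1\|g_k(v,\cdot)\|_2^2\,dv\lesssim\lambda^{\sigma k},\qquad
\int_{-1}^1P_{n,m}(v)\,dv\lesssim M^{2n}\lambda^{n+m}.
\]
\end{lem}

\begin{proof}
The Fourier transform of $g_k(v,\cdot)$ at $r$ is $(\hat\psi(\lambda^{k+1}r)-\hat\psi(\lambda^kr))\hat\mu(r,rv)$. The first factor is $O(\min(1,\lambda^k|r|))$, hence $O((\lambda^k|r|)^{\sigma/2})$. By Plancherel's theorem and the change of variables $\zeta=(r,rv)$, the first integral is
\[
\lesssim\lambda^{\sigma k}\int_{\R^2}|\hat\mu(\zeta)|^2|\zeta|^{\sigma-1}d\zeta .
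\]
This last integral is a constant multiple of the energy $\iint|z-z'|^{-1-\sigma}d\mu(z)\,d\mu(z')$, by \cite[Theorem 3.10]{Mat15}. It is finite because $1+\sigma<s$.

For the second estimate, partition $\R$ into consecutive intervals of length $\lambda^{n+m}$. Let $N_i$ be the number of words $w$ with $p_va_w$ in the $i$-th interval. The Cauchy--Schwarz inequality gives
\[
P_{n,m}(v)\lesssim\sum_iN_i^2\le\#\{(w,w'):|p_v(a_w-a_{w'})|\le\lambda^{n+m}\}.
\]
A couple with $w\ne w'$ is counted on the right for a set of $v$ of measure $O(\lambda^{n+m}/|a_w-a_{w'}|)$. By \eqref{sep}, the second integral is therefore
\[
\lesssim M^n+\lambda^{n+m}M^{2n}\sum_{j\ge0}(M\lambda)^{-j}.
\]
The series converges, and $M^n\le M^{2n}\lambda^{n+m}$ because $m\le(s-1)n$.
\end{proof}

\subsection{Large fluctuations}

Define
\[
\gamma=\operatorname*{ess\,sup}_{v\in[-1,1]}\ \limsup_{k\to\infty}\frac{\log\|g_k(v,\cdot)\|_\infty}{k\log(1/\lambda)}\ \in[-\infty,1].
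\]
We will prove that $\gamma<0$. In this subsection and the next one, \emph{we assume that $\gamma\ge0$}. By \eqref{sup}, for every $\eta>0$, almost every $v$ satisfies, for all large $k$,
\begin{equation}\label{growth}
F_i(v)\le\lambda^{-\gamma i-\eta k}\qquad(0\le i\le k).
\end{equation}

Consider the sets of nearly maximal fluctuation
\[
B_k^\eta(v)=\{\xi:|g_k(v,\xi)|\ge\lambda^{-\gamma k+\eta k}\}.
\]
They shrink as $\eta$ decreases. A number $c>0$ is called \emph{admissible} if there exists $\eta>0$ such that, for almost every $v$, we have $|B_k^\eta(v)|\le\lambda^{ck}$ for all large $k$.

Lemma \ref{moments} and Chebyshev's inequality give $\int|B_k^\eta(v)|\,dv\lesssim\lambda^{(\sigma-2\eta)k}$. By Markov's inequality and the Borel--Cantelli lemma,
\begin{equation}\label{start}
\text{every $c\in(0,s-1)$ is admissible.}
\end{equation}

\subsection{Averaging over aligned couples}

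\begin{prop}\label{square}
If $c$ is admissible, then so is every positive $c'<\frac{2s}{s+1}\,c$.
\end{prop}

\begin{proof}
Let $\eta_0$ be the parameter that makes $c$ admissible. Let $\eta\le\eta_0/8$ be small. For large $k$, put
\[
n=\Bigl\lceil\frac{k}{s+1}\Bigr\rceil,\qquad u=k-n,\qquad m=u-n,\qquad j=\Bigl\lceil\frac{4\eta k}{s-1}\Bigr\rceil .
\]
Then $0\le m\le(s-1)n$ and $u\ge k/2$. If $\eta$ is small enough, we also have $j\le n/2$.

Let $\mathcal R_k$ be the set of $v$ that satisfy \eqref{growth} together with
\begin{equation}\label{regular}
|B_u^{\eta_0}(v)|\le\lambda^{cu},\qquad P_{n,m}(v)\le M^{2n}\lambda^{n+m-\eta k}.
\end{equation}
By Lemma \ref{moments} and the Borel--Cantelli lemma, almost every $v$ belongs to $\mathcal R_k$ for all large $k$.

\smallskip
\emph{Step 1: a large fluctuation produces many couples.}
Let $v\in\mathcal R_k$ and $\xi\in B_k^\eta(v)$. Call $w\in\Delta^n$ \emph{large} if
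\[
|g_u(v,\xi_w)|\ge\lambda^{-\gamma u+3\eta k}.
\]
By \eqref{active} and \eqref{growth}, the words that are not large contribute $O(\lambda^{-\gamma k+2\eta k})$ to \eqref{renorm}. This is negligible compared with $|g_k(v,\xi)|$. By \eqref{sup} and \eqref{growth}, every term satisfies $|g_u(v,\xi_w)|\lesssim\lambda^{-\gamma u-\eta k}$. The number of large words is therefore
\[
\gtrsim(M\lambda)^n\lambda^{-\gamma n+2\eta k}.
\]
On the other hand, $(M\lambda)^{-j}=\lambda^{(s-1)j}\le\lambda^{4\eta k}$. By \eqref{active} and \eqref{growth}, the number of large words with a given prefix of length $j$ is
\[
\lesssim(M\lambda)^n\lambda^{-\gamma n+3\eta k},
\]
which is negligible in comparison. Since $\gamma\ge0$, there are $\gtrsim(M\lambda)^{2n}\lambda^{4\eta k}$ couples $(w,w')$ of large words that differ within their first $j$ letters.

For such a couple, $|a_w-a_{w'}|\gtrsim\lambda^j$ by \eqref{sep}, whereas $|p_v(a_w-a_{w'})|\le2R\lambda^n$. So the second coordinates of $a_w$ and $a_{w'}$ differ by at least $c_0\lambda^j$, for a constant $c_0>0$. Let $\mathcal P$ be the set of all couples in $\Delta^n\times\Delta^n$ with this last property. It does not depend on $v$ or $\xi$.

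\smallskip
\emph{Step 2: freezing the direction.}
Partition $[-1,1]$ into intervals $I$ of equal length $\ell$, comparable to $\lambda^{u+5\eta k}$. Fix one that meets $\mathcal R_k$, choose $v_I\in I\cap\mathcal R_k$, and put $B=B_u^{\eta_0}(v_I)$. By \eqref{lip} and \eqref{growth},
\[
\|g_u(v,\cdot)-g_u(v_I,\cdot)\|_\infty\lesssim\lambda^{-\gamma u+4\eta k}\qquad(v\in I).
\]
Moreover, $3\eta k\le\frac34\eta_0u$. So, for large $k$ and $v\in I$, every large word $w$ satisfies $\xi_w\in B$. Step 1 now gives
\begin{equation}\label{second}
\int_{I\cap\mathcal R_k}|B_k^\eta(v)|\,dv\lesssim(M\lambda)^{-2n}\lambda^{-4\eta k}\sum_{(w,w')\in\mathcal P}\int_I\int_\R\mathbf 1_B(\xi_w)\mathbf 1_B(\xi_{w'})\,d\xi\,dv .
\end{equation}

\smallskip
\emph{Step 3: independence of the two positions.}
Put
\[
\Phi(\tau)=|B\cap(B-\tau)|,\qquad\tau_{ww'}(v)=\lambda^{-n}p_v(a_w-a_{w'}).
\]
Since $\xi_{w'}=\xi_w+\tau_{ww'}(v)$, the inner integral in \eqref{second} equals $\lambda^n\Phi(\tau_{ww'}(v))$. For $(w,w')\in\mathcal P$, the function $\tau_{ww'}$ is affine, and the absolute value of its slope lies between $c_0\lambda^{j-n}$ and $O(\lambda^{-n})$. The lower bound on the slope gives
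\[
\int_I\Phi(\tau_{ww'}(v))\,dv\lesssim\lambda^{n-j}\int_{\tau_{ww'}(I)}\Phi(\tau)\,d\tau .
\]
The upper bound shows that, for large $k$, the interval $\tau_{ww'}(I)$ lies within $\lambda^m$ of $\tau_{ww'}(v_I)$. So each real number belongs to at most $P_{n,m}(v_I)$ of these intervals. Finally, $\int\Phi=|B|^2$. By \eqref{regular}, the right-hand side of \eqref{second} is
\[
\lesssim(M\lambda)^{-2n}\lambda^{-4\eta k}\cdot\lambda^{2n-j}\cdot M^{2n}\lambda^{n+m-\eta k}\cdot\lambda^{2cu}
\ \lesssim\ \ell\,\lambda^{2cu-j-10\eta k}.
\]
Summing over $I$, we obtain
\[
\int_{\mathcal R_k}|B_k^\eta(v)|\,dv\lesssim\lambda^{2cu-j-10\eta k}.
\]
As $k\to\infty$, the exponent divided by $k$ tends to $\frac{2s}{s+1}c-\frac{4\eta}{s-1}-10\eta$. This exceeds $c'$ when $\eta$ is small. Markov's inequality and the Borel--Cantelli lemma show that $c'$ is admissible.
\end{proof}

\subsection{Proof of Theorem \ref{interval}}

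Suppose that $\gamma\ge0$. Since $2s/(s+1)>1$, \eqref{start} and finitely many applications of Proposition \ref{square} show that $2$ is admissible. So there is $\eta\in(0,1/4)$ such that, for almost every $v$ and all large $k$,
\[
|B_k^{2\eta}(v)|\le\lambda^{2k}.
\]
Take such a $v$, which we may assume to satisfy \eqref{growth} as well, and let $k$ be large. If $B_k^\eta(v)$ contained a point $\xi$, then \eqref{lip} would show that $B_k^{2\eta}(v)$ contains the interval of radius $\lambda^{(1+3\eta)k}$ around $\xi$. This interval is too long. Hence $B_k^\eta(v)$ is empty for almost every $v$ and all large $k$. This gives $\gamma\le\gamma-\eta$, a contradiction.

Thus $\gamma<0$. For almost every $v$, the functions $f_k(v,\cdot)$ converge uniformly, so $(p_v)_*\mu$ has a continuous density. The set where this density is positive is open, nonempty and contained in $p_v(K')\subset p_v(K)$. Exchanging the two coordinates takes care of the remaining directions. \qed

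\subsection{Proof of Theorem \ref{main}}

If $\dim K>1$, combine Theorems \ref{interval} and \ref{fixed}. If $\dim K\le1$, the upper bound follows from $\Vis_\theta(K)\subset K$, and the lower bound from Marstrand's theorem. \qed

\end{document}
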